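\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\C}{\mathcal C}
\newcommand{\g}{\mathrm g}
\newcommand{\eg}{\mathrm{eg}}
\DeclareMathOperator{\crno}{cr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\gain}{gain}

\title{A Linear Hanani--Tutte Theorem for All Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a graph with a Hanani--Tutte drawing on a surface of genus $g$ embeds into a surface of genus $O(g)$ with the same orientability. The proof uses no forbidden minors. A loss of a constant factor is necessary, for the Euler genus as well as for the genus. This disproves a conjecture of Schaefer and \v{S}tefankovi\v{c} and shows that the strong Hanani--Tutte theorem holds on only finitely many surfaces. We also give a counterexample on the orientable surface of genus three.
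\end{abstract}

\section{Introduction}

Two edges are \emph{independent} if they have no common endpoint. In a \emph{Hanani--Tutte drawing}, or \emph{HT-drawing}, every two independent edges cross evenly. The \emph{strong Hanani--Tutte theorem holds} on a closed surface if all graphs with an HT-drawing on this surface also embed into it.

Colin de Verdi\`ere, Kalu\v{z}a, Pat\'ak, Pat\'akov\'a and Tancer~\cite{CKPPT} gave a direct proof for the projective plane, with a view to other surfaces. We determine, up to a constant factor, what is true on all surfaces. Let $M_g$ and $N_g$ be the orientable and the nonorientable surface of genus $g$.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ such that every graph with an HT-drawing on $M_g$ embeds into $M_{Cg}$, and every graph with an HT-drawing on $N_g$ embeds into $N_{Cg}$.
\end{theorem}

The proof gives $C=10^7$, which we have not optimized. Write $\g(G)$ and $\eg(G)$ for the genus and the Euler genus of $G$. Allowing HT-drawings in place of embeddings defines the \emph{$\Z_2$-genus} $\g_0(G)$ and the \emph{Euler $\Z_2$-genus} $\eg_0(G)$. Theorem~\ref{t:main} gives $\g\le C\g_0$ and $\eg\le C\eg_0$. Neither inequality holds with $C$ close to $1$.

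\begin{theorem}\label{t:counter}
\begin{enumerate}
\item[(a)] For every $\varepsilon>0$ there is a graph with $\eg(G)>(4/3-\varepsilon)\,\eg_0(G)$. The strong Hanani--Tutte theorem fails on $N_g$ for all sufficiently large $g$.
\item[(b)] For every $\varepsilon>0$ there is a graph with $\g(G)>(2-\varepsilon)\,\g_0(G)$. The strong Hanani--Tutte theorem fails on $M_3$.
\end{enumerate}
\end{theorem}

\paragraph{The Hanani--Tutte theorem on surfaces and related results.}
The planar theorem is due to Hanani~\cite{Hanani} and Tutte~\cite{Tutte}. It was extended to the projective plane by Pelsmajer, Schaefer and Stasi~\cite{PSS}, and to the torus by Fulek, Pelsmajer and Schaefer~\cite{FPS}. Schaefer and \v{S}tefankovi\v{c}~\cite{SS} conjectured that $\g_0=\g$ and that $\eg_0=\eg$. Fulek and Kyn\v{c}l~\cite{FKcounter} refuted the first conjecture, with counterexamples on $M_g$ for all $g\ge4$ and a ratio of $5/4$. The second conjecture remained open, and no counterexample was known on any nonorientable surface.

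Fulek and Kyn\v{c}l~\cite{FKminors} also bounded $\g$ by a function of $\g_0$, and $\eg$ by a function of $\eg_0$, assuming a statement on unavoidable minors that Robertson and Seymour have since written up~\cite{RS}. No explicit function was obtained in this way; see~\cite{FKrank}.

We do not obtain the complete list of surfaces on which the exact theorem holds. The undecided ones are now $M_2$ and finitely many nonorientable surfaces, including the Klein bottle. We have not computed the threshold in Theorem~\ref{t:counter}(a).

\paragraph{Our approach.}
In an embedding, the corners at a vertex form a perfect matching on the sides of the incident edges. We show that an HT-drawing is described in the same way, with the matching replaced by a binary self-dual code. Euler's formula survives, with the number of faces replaced by the dimension of a Tanner code~\cite{Tanner}. For Theorem~\ref{t:main}, we simplify this structure by operations that cost nothing, and we prove that only $O(g)$ edges remain when no operation applies. For Theorem~\ref{t:counter}, we find codes with more ``faces'' than any embedding can have.

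Rank descriptions of HT-drawings were developed in~\cite{SS,FKrank,Bikeev}; see~\cite{Mohar} for embeddings. The projective HT-drawings of~\cite{CKPPT} are the case of rank one, and Lemma~\ref{l:scheme} below is a variant of these descriptions. Treating transitions at vertices as isotropic subspaces is in the spirit of Bouchet~\cite{Bouchet}. Our orientable examples adapt the drawing of $K_{3,4}$ and the use of a grid from~\cite{FKcounter}.

\paragraph{Organization of the paper.}
Sect.~\ref{s:drawings} translates drawings into codes. Sects.~\ref{s:main} and~\ref{s:counter} derive the two theorems from three propositions, whose proofs occupy Sects.~\ref{s:reductions}--\ref{s:code}.

\section{Hanani--Tutte Drawings and Codes}\label{s:drawings}

Linear algebra is over $\Z_2$ unless stated otherwise. We identify sets with their characteristic vectors and write $\one$ for the all-ones vector. A vector is \emph{even} if its weight is even. The graph $G$ is simple and has no isolated vertices, and $Z(G)$ is its cycle space. For a vector $c$ indexed by edges, $c_v$ is its restriction to the edges at $v$. Drawings are in general position, and $\crno(e,f)$ counts crossings modulo $2$.

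\paragraph{Schemes.}
A \emph{scheme} $T$ assigns to every vertex $v$ a matrix $T_v$, indexed by the edges at $v$, with $T_v+T_v^\top=I+J$. Here $J$ is the all-ones matrix. The scheme is \emph{oriented} if all diagonals vanish. Put
\[
\Omega_T(c,d)=c\cdot d+\sum_v d_v\cdot T_vc_v\qquad(c,d\in Z(G)).
\]
This form is symmetric. For an oriented scheme $c_v\cdot T_vc_v\equiv\binom{|c_v|}{2}\equiv|c_v|/2$, so $\Omega_T$ is alternating.

\begin{lemma}\label{l:scheme}
If $G$ has an HT-drawing on a surface of Euler genus $r$, then it has a scheme with $\rk\Omega_T\le r$, which is oriented if the surface is orientable. Conversely, if $\rk\Omega_T=r$, then $G$ has an HT-drawing on $M_{r/2}$ when $\Omega_T$ is alternating, and on $N_r$ otherwise.
\end{lemma}

\begin{proof}
Consider any drawing on a surface $S$. Choose small disks around the vertices and orient them, coherently if $S$ is orientable. List the edges at $v$ along the boundary of its disk, and let $T^0_v(e,f)=1$ exactly when $e$ precedes $f$.

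Outside the disks, represent $c\in Z(G)$ by its edges and $d\in Z(G)$ by parallel copies of its edges, the copy of $e$ meeting each disk immediately after $e$. Let $\tau_e$ be the crossing parity of $e$ and its copy; it is $1$ if $S$ is orientable. Inside each disk, join the ends of $c$ in pairs, and likewise those of $d$. The intersection number of the two homology classes is
\[
[c]\cdot[d]=\sum_e\tau_ec_ed_e+\sum_{e\ne f}\crno(e,f)d_ec_f+\sum_vd_v\cdot T_v^0c_v.
\]
Add the crossing parities of the pairs of edges at $v$ to $T^0_v$, and put $1+\tau_e$ on the diagonal at one end of $e$. The resulting scheme $T'$ satisfies
\begin{equation}\label{e:form}
[c]\cdot[d]=\Omega_{T'}(c,d)+\sum_{(e,f)\text{ independent}}\crno(e,f)d_ec_f.
\end{equation}
The first claim follows, as the rank of the intersection form is the Euler genus of $S$.

Now let $T$ be given, and let $S$ be the surface in the second claim. By the classification of symmetric bilinear forms, $\Omega_T$ is the pullback of the intersection form under a linear map $Z(G)\to H_1(S;\Z_2)$. Realize this map by a drawing: put a spanning forest in a disk and draw each other edge in its prescribed class. By~\eqref{e:form}, the symmetric form
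\[
\sum_vd_v\cdot(T_v+T'_v)c_v+\sum_{(e,f)\text{ independent}}\crno(e,f)d_ec_f
\]
vanishes on $Z(G)\times Z(G)$. The vertex stars $\delta_v$ span $Z(G)^\perp$, so its matrix is a sum of matrices $\delta_v\delta_v^\top$ and $\delta_ve^\top+e\delta_v^\top$. On independent pairs the former vanish, and so do the latter if $v\in e$. If $v\notin e$, the latter matrix records the effect of pulling $e$ over $v$. Performing these moves yields an HT-drawing.
\end{proof}

\paragraph{Systems.}
A \emph{code} on a set $X$ is a subspace $K\subseteq\Z_2^X$, and its elements are \emph{words}. It is \emph{self-orthogonal} if $K\subseteq K^\perp$ and \emph{self-dual} if $K=K^\perp$. A self-dual code contains $\one$ and has only even words. We identify a perfect matching of $X$ with the self-dual code spanned by its pairs.

\begin{definition}
Let $\Gamma=(V,E)$ be a multigraph without isolated vertices, possibly with loops, and let $X_v$ be the set of half-edges at $v$. A \emph{system} $\Sigma=(\Gamma,B,L)$ specifies, for every $v$, a perfect matching $B_v$ and a self-dual code $L_v$ on $X_v$ such that $B_v\cap L_v=\{0,\one\}$.

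In an \emph{oriented system} the edges are also directed, and the function
\[
Q_v(x)=\tfrac12\bigl(\mathrm{out}(x)-\mathrm{in}(x)\bigr)\bmod2
\]
vanishes on $B_v$ and $L_v$. Here $\mathrm{out}(x)$ and $\mathrm{in}(x)$ count the outgoing and incoming half-edges in $x$.
\end{definition}

For even vectors, $Q_v(x+y)=Q_v(x)+Q_v(y)+x\cdot y$. Thus $Q_v$ vanishes on a matching exactly when each pair has one incoming and one outgoing half-edge. Two matchings intersect in $\{0,\one\}$ exactly when together they form a single cycle.

For a family $K=(K_v)$ of codes, let $\C(K)$ consist of the vectors in $\Z_2^E$ that induce a word of $K_v$ at every $v$, and let $f(K)=\dim\C(K)$. The pairs of $B$ link the edges into $f(B)$ closed trails, the \emph{$B$-cycles}. A $B$-cycle of length two through two distinct vertices is a \emph{digon}. If $\Gamma$ has $c(\Gamma)$ components, we put
\[
\gamma(\Sigma)=2c(\Gamma)-|V|+|E|-f(B)-f(L).
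\]

Order each pair of $B_v$, with the outgoing half-edge first in the oriented case. A vector on $X_v$ then has the form $(s,s+c)$, where $s$ and $c$ are indexed by the pairs.

\begin{lemma}\label{l:local}
The self-dual codes $L_v$ with $B_v\cap L_v=\{0,\one\}$ are exactly the codes
\begin{equation}\label{e:local}
\{(s,s+c): c\text{ even},\ s\in T_vc+\{0,\one\}\},\qquad\text{where } T_v+T_v^\top=I+J.
\end{equation}
Those on which $Q_v$ vanishes are exactly those given by a matrix with zero diagonal.
\end{lemma}

\begin{proof}
The product of $(s,s+c)$ and $(s',s'+c')$ is $s\cdot c'+c\cdot s'+c\cdot c'$, and $Q_v(s,s+c)=s\cdot c+|c|/2$. Hence the codes~\eqref{e:local} have the stated properties.

Conversely, $(s,s+c)\mapsto c$ maps $L_v$ onto the even vectors with kernel $\{0,\one\}$, so $s=s(c)$ is determined up to $\one$. Fix a matrix $T^0$ with zero diagonal and $T^0+(T^0)^\top=I+J$. The form $c'\cdot(s(c)+T^0c)$ on even vectors is symmetric, and it is alternating if $Q_v$ vanishes on $L_v$. Extend it to a matrix of the same kind and add $T^0$.
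\end{proof}

The \emph{double} of $G$ is the pair $(\Gamma,B)$ obtained by replacing each edge with a digon. In the oriented case its two edges get opposite directions.

\begin{lemma}\label{l:double}
If a system $\Sigma$ on the double of $G$ and a scheme $T$ are related by~\eqref{e:local}, then $\gamma(\Sigma)=\rk\Omega_T$. If all $L_v$ are matchings, then $G$ embeds into a surface of Euler genus $\gamma(\Sigma)$, which is orientable if $\Sigma$ is oriented.
\end{lemma}

Here, also in the unoriented case, the two ends of a digon order its edges oppositely.

\begin{proof}
We have $\gamma(\Sigma)=2c(G)-|V(G)|+|E(G)|-f(L)$. A word of $\C(L)$ is given by $c\in Z(G)$ and constants $\alpha_v$ such that
\[
c_e+(T_uc_u)_e+(T_vc_v)_e=\alpha_u+\alpha_v\qquad\text{for all }e=uv.
\]
These constants exist exactly when the left-hand side is orthogonal to $Z(G)$, that is, when $c$ lies in the radical of $\Omega_T$. There are then $2^{c(G)}$ choices. This proves the first claim.

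If all $L_v$ are matchings, glue a disk along each of the $f(L)$ closed walks that they define in $G$. Each edge is used twice, and the link of each vertex is a single cycle. In the oriented case the two uses have opposite directions. We obtain a closed surface for each component of $G$, and we take their connected sum.
\end{proof}

\section{Proof of the Linear Hanani--Tutte Theorem}\label{s:main}

A \emph{resolution} of $\Sigma=(\Gamma,B,L)$ is a family $R$ of matchings such that $(\Gamma,B,R)$ is a system. If $\Sigma$ is oriented, this system must be oriented with the same directions. Resolutions exist, since the pairs of each $B_v$ can be joined cyclically. Define the \emph{defect} by
\[
\df(\Sigma)=f(L)-\max_Rf(R).
\]

\paragraph{Reduced systems.}
Let $K$ be a self-dual code on $X$, let $S\subseteq X$, and put $S'=X\setminus S$. Write $K_S$ for the subcode supported in $S$. The restriction of $K$ to $S$ is the dual of $K_S$. Therefore the form $x|_S\cdot y|_S=x|_{S'}\cdot y|_{S'}$ on $K$ has radical $K_S\oplus K_{S'}$ and rank
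\[
\lambda_K(S)=|S|-2\dim K_S=\lambda_K(S').
\]
For a matching, $\lambda_K(S)$ counts the pairs that \emph{cross} $S$, that is, meet both $S$ and $S'$. The \emph{excess} of $S\subseteq X_v$ is
\[
e_v(S)=|S|-1-\dim(B_v)_S-\dim(L_v)_S=\tfrac12\bigl(\lambda_{B_v}(S)+\lambda_{L_v}(S)\bigr)-1.
\]
It equals $-1$ for $S=\emptyset$ and $S=X_v$. Otherwise it is the codimension of $(B_v)_S\oplus(L_v)_S$ among the even vectors on $S$, and so it is nonnegative. Call $S$ \emph{small} if it is contained in a pair of $B_v$. The \emph{bundle} $uv$ is the set of all edges between $u$ and $v$.

\begin{definition}
A nonempty connected system is \emph{reduced} if
\begin{enumerate}
\item[(R1)] it has no loops, and all degrees are at least $8$;
\item[(R2)] every digon is an entire bundle;
\item[(R3)] $e_v(S)\ge1$ whenever neither $S$ nor $X_v\setminus S$ is small.
\end{enumerate}
\end{definition}

The proof rests on the next two statements, proved in Sects.~\ref{s:reductions} and~\ref{s:size}.

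\begin{proposition}\label{p:reduce}
If a nonempty connected system $\Sigma$ is not reduced, then there is a system $\Sigma'$ with a smaller value of $\sum_v3^{|X_v|}$ such that $\gamma(\Sigma')\le\gamma(\Sigma)$ and $\df(\Sigma)\le\df(\Sigma')$. The same holds for oriented systems.
\end{proposition}

\begin{proposition}\label{p:size}
A reduced system $\Sigma$ has at most $7\cdot10^6\,\gamma(\Sigma)$ edges.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We claim that $\df(\Sigma)\le7\cdot10^6\,\gamma(\Sigma)$ for every system, oriented or not. For reduced systems this follows from $\df(\Sigma)\le f(L)\le|E|$ and Proposition~\ref{p:size}. Both sides are additive over components, so the claim follows by induction from Proposition~\ref{p:reduce}.

Let $G$ have an HT-drawing on a surface of Euler genus $r$. Lemmas~\ref{l:scheme}, \ref{l:local} and~\ref{l:double} give a system $\Sigma$ on the double of $G$ with $\gamma(\Sigma)\le r$, oriented if the surface is orientable. By Lemma~\ref{l:double}, an optimal resolution gives an embedding of Euler genus $\gamma(\Sigma)+\df(\Sigma)\le(7\cdot10^6+1)r$, which is orientable in the oriented case. Adding handles or crosscaps finishes the proof with $C=10^7$.
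\end{proof}

\section{Counterexamples}\label{s:counter}

\paragraph{Euler genus.}
Let $q=2^m$. A \emph{flag} is a tuple $(x,y,a,b)\in\F_q^4$ with $y=ax+b$. It joins the \emph{point} $(x,y)$ to the \emph{line} $(a,b)$. The $q$ flags at a line are parametrized by $x$, and those at a point by $a$. An \emph{affine parameter} is any nonconstant affine function of this coordinate. We prove the following in Sect.~\ref{s:code}.

\begin{proposition}\label{p:code}
For every $\varepsilon>0$ there are arbitrarily large $q=2^m$, a set $N$ of positive integers, and a binary code $K$ on the flags such that
\begin{enumerate}
\item[(i)] $\dim K\ge(1/4-\varepsilon)q^3$;
\item[(ii)] $q-1$ divides no sum $n+n'$ with $n,n'\in N$;
\item[(iii)] at every point and every line, and for every affine parameter $t$, each word of $K$ restricts to an $\F_q$-linear combination of $1$ and the functions $t^n$, $n\in N$.
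\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:counter}(a)]
Let $G$ be the bipartite graph formed by the flags with all four coordinates nonzero. It has $2(q-1)^2$ vertices, is $(q-2)$-regular, and has no $4$-cycle. Euler's formula gives
\[
\eg(G)\ge\tfrac23|E(G)|-|V(G)|=\tfrac23q^3-O(q^2).
\]

Let $K^1$ be the subcode of $K$ supported in $E(G)$, so that $\dim K^1\ge\dim K-4q^2$. The map
\[
(x,y,a,b)\mapsto(x/y,\,1/y,\,a/b,\,1/b)
\]
is an automorphism of $G$. Let $K^2$ be the image of $K^1$ under it.

Fix a vertex $v$, and use the affine parameter $t=y$ if $v$ is a line and $t=b$ if $v$ is a point. Let $A_i$ be the restriction of $K^i$ to the edges at $v$, and extend its words by zero to all $t\in\F_q^*$. Words of $K^1$ vanish at $t=0$, so $A_1$ lies in the span of the characters $t^n$, $n\in N$. Hence $A_2$ lies in the span of the characters $t^{-n}$, $n\in N$. By (ii), both $A_i$ are self-orthogonal and $A_1\cap A_2=0$. In particular, $K^1,K^2\subseteq Z(G)$ and $K^1\cap K^2=0$.

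Choose a basis $w_1,w_2,\dots$ of the vectors on the edges at $v$ that begins with a basis of $A_1$ and ends with a basis of $A_2$. Define $T_v$ by
\[
w_i\cdot T_vw_j=\begin{cases}w_i\cdot(I+J)w_j&\text{if }i<j,\\0&\text{otherwise.}\end{cases}
\]
Then $T_v+T_v^\top=I+J$, and $T_v$ is zero on $A_1$ and the identity on $A_2$. Use this matrix at points, and exchange the roles of $A_1$ and $A_2$ at lines.

For $c\in K^1\cup K^2$, only one side of the bipartition contributes to $\sum_vd_v\cdot T_vc_v$, and it contributes $c\cdot d$. Thus $K^1\oplus K^2$ lies in the radical of $\Omega_T$. By Lemma~\ref{l:scheme},
\[
\eg_0(G)\le q^3-2\dim K^1\le(\tfrac12+2\varepsilon)q^3+8q^2.
\]
This proves the claim on the ratio.

Finally, fix $G$ with $\eg(G)>\eg_0(G)=r$. For $j\ge1$, the disjoint union of $G$ and $j$ copies of $K_5$ has an HT-drawing on $N_{r+j}$. Its Euler genus is $\eg(G)+j>r+j$, because the Euler genus is additive over components~\cite[Sect.~4.4]{MT}.
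\end{proof}

\paragraph{Orientable genus.}
Here we first turn a system into a graph.

\begin{lemma}\label{l:grid}
Let $\Sigma$ be an oriented system with $k$ vertices, $\ell\ge3$ edges and a single $B$-cycle. Suppose that its edges cannot be partitioned into more than $t$ closed directed trails. Then some graph $G$ satisfies
\[
2\g_0(G)\le\ell-k+1-f(L),\qquad2\g(G)\ge\ell-k+1-t.
\]
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_\ell$ be the vertices along the $B$-cycle, with repetitions. Take a plane cylindrical grid with $\ell$ spokes and $3\ell$ concentric rings. Join the $i$th vertex of its outer ring to $v_i$, and call the result $G$.

At each grid vertex of the double of $G$, use the matching given by the corners in the plane, with the new edges pointing outwards. These matchings link the edges into the boundaries of the bounded faces of the grid and $\ell$ further trails. For a suitable orientation of the plane, the $i$th trail runs from $v_i$ to $v_{i+1}$. Identify these trails with the edges of $\Sigma$, and use the codes of $\Sigma$ at the remaining vertices. By Euler's formula for the grid, this oriented system has $\gamma=\ell-k+1-f(L)$. The first bound follows from Sect.~\ref{s:drawings}.

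Now embed $G$ into $M_h$, where we may assume $h<\ell$. The grid contains $\ell$ disjoint subgraphs, each induced by three consecutive rings. One of them has a regular neighbourhood of genus zero. It is $3$-connected, so by Whitney's theorem its rotations are the standard ones, up to a common reflection. Hence all outward spokes leave its middle ring on the same side.

Keep this ring minus one edge, together with the paths along the spokes to the vertices $v_i$, and contract the ring. The $\ell$ paths leave the contracted vertex in their cyclic order. The facial walks of this rotation system therefore partition the edges of $\Sigma$ into closed directed trails. So there are at most $t$ of them, and $2-2h\le(k+1)-\ell+t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:counter}(b)]
Let $\omega$ generate $\F_4^*$. Take vertices $a,b,c$ and directed edges $ab_x$, $bc_x$, $ca_x$ for $x\in\F_4$. Let $B$ pair $ab_x$ with $bc_x$, $bc_x$ with $ca_x$, and $ca_x$ with $ab_{x+1}$. There are two $B$-cycles.

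At each vertex let $L_v$ consist of the pairs $(\varphi,\psi)$ of even vectors on the incoming and outgoing edges for which $\varphi(x)+\psi(\omega x)$ is constant. This code is self-dual, and $|\varphi|\equiv|\psi|\pmod4$. Even vectors on $\F_4$ are the $\Z_2$-affine functions, and no nonzero linear part is invariant under $\omega$. Hence $B_v\cap L_v=\{0,\one\}$. A word of $\C(L)$ is given by an even vector on the edges $ab_x$ and two constants, since $\omega^3=1$ makes the condition at $a$ automatic. Thus $f(L)=5$.

Add an edge $e$ from $a$ to $b$ and an edge $e'$ from $b$ to $a$. Extend $L_a$ and $L_b$ by the word $\{e,e'\}$. At $b$, replace the pair $\{ab_0,bc_0\}$ by $\{ab_0,e'\}$ and $\{e,bc_0\}$. At $a$, replace $\{ca_\omega,ab_{\omega+1}\}$ by $\{ca_\omega,e\}$ and $\{e',ab_{\omega+1}\}$. A word in the new $B_v\cap L_v$ agrees on $e$ and $e'$, so it is constant on the old pairs and hence constant.

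We have an oriented system with one $B$-cycle, $14$ edges and $f(L)=6$. Every closed directed trail uses one of the five edges from $a$ to $b$. Lemma~\ref{l:grid} gives a graph with $\g_0(G)\le3$ and $\g(G)\ge4$.

For the ratio, let $8\mid n$. There are self-dual codes $K,K'$ of length $n$, with all weights divisible by $4$, such that $K\cap K'=\{0,\one\}$. Indeed, $|x|/2$ is a nondegenerate quadratic form on the even vectors modulo $\one$. A direct sum of extended Hamming codes gives a totally singular subspace of half the dimension, and such a subspace has a totally singular complement.

Take a directed cycle $v_1\dots v_n$ and replace each edge by $n$ copies indexed by $\Z_n$. Let $B$ pair equal indices, except at $v_1$, where it shifts the index by one. Assign $K$ and $K'$ alternately to the bundles. At $v_i\ne v_1$ take the direct sum of the two assigned codes, and at $v_1$ take any code allowed in an oriented system. The code at $v_1$ imposes $n$ conditions, so $f(L)\ge n^2/2-n$. Lemma~\ref{l:grid} with $t=n$ gives $2\g_0(G)\le n^2/2+1$ and $2\g(G)\ge(n-1)^2$.
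\end{proof}

\section{Reductions}\label{s:reductions}

We prove Proposition~\ref{p:reduce}. Each operation below turns $\Sigma$ into a system $\Sigma'$ with $\gamma(\Sigma')\le\gamma(\Sigma)$ and $\df(\Sigma)\le\df(\Sigma')$, and takes oriented systems to oriented systems.

\paragraph{Splitting a vertex.}
Suppose that $X_v=S\sqcup S'$, that neither part is small, and that $e_v(S)=0$. Put $\lambda=\lambda_{L_v}(S)\in\{0,1,2\}$, so that $2-\lambda$ pairs of $B_v$ cross $S$. There is a surjective linear map $\pi\colon L_v\to\Z_2^\lambda$, with kernel $(L_v)_S\oplus(L_v)_{S'}$, such that $x|_S\cdot y|_S=\pi(x)\cdot\pi(y)$. This is clear for $\lambda\le1$. For $\lambda=2$ we have $S\in B_v$, hence $S\notin L_v$. The form is then not alternating, so it has an orthonormal basis modulo its radical.

Replace $v$ by two vertices, carrying $S$ and $S'$, joined by $\lambda$ new edges. Both have smaller degree than $v$. Give them the self-dual codes
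\[
\{(x|_S,\pi(x)):x\in L_v\}\quad\text{and}\quad\{(x|_{S'},\pi(x)):x\in L_v\}.
\]
Keep the pairs of $B_v$ that do not cross $S$. Two half-edges are left at each new vertex, and they form a new pair. If a word lies in both the matching and the code of the first vertex, then after possibly adding $\one$ it vanishes on the new pair. It then lies in $(B_v)_S\cap(L_v)_S=0$. The second vertex is symmetric, so we have a system.

In the oriented case we direct the new edges as follows.
\begin{itemize}
\item If $\lambda=0$, then $S\in L_v$, so $Q_v(S)=0$ and each new pair already has one incoming and one outgoing half-edge.
\item If $\lambda=1$, the new edge follows the direction of its $B$-cycle.
\item If $\lambda=2$, fix $x\in L_v$ with $\pi(x)=(1,0)$. Direct the two new edges oppositely, so that $Q$ vanishes on $(x|_S,\pi(x))$. As $Q_v(x)=0$, it also vanishes on $(x|_{S'},\pi(x))$.
\end{itemize}
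Each new code is spanned by words of $L_v$, the word $\one$, and, if $\lambda=2$, the word just considered. So $Q$ vanishes on it.

The value $f(L)$ is unchanged. For $\lambda=1,2$ the number of $B$-cycles grows by $\lambda-1$, and $\gamma$ is unchanged. For $\lambda=0$ this number drops by at most one, and it grows by one if $\Gamma$ becomes disconnected. So $\gamma$ does not increase.

Given a resolution of $\Sigma'$, concatenate its two matchings along the new edges. At each new vertex, the cycle formed with the matching of $B$ becomes a path when the new pair is removed, and these two paths join into one cycle on $X_v$. We get a resolution of $\Sigma$ with the same number of closed trails. Hence $\df(\Sigma)\le\df(\Sigma')$.

\paragraph{Deleting a loop or a digon.}
Let $p$ be a pair of $B_v$, where $|X_v|\ge4$; then $p\notin L_v$. To \emph{delete} $p$, remove it from $X_v$ and $B_v$, and replace $L_v$ by the restriction of $L_v\cap p^\perp$ to $X_v\setminus p$. This restriction is injective and preserves products and $Q_v$. So the new code is self-dual, and it meets the new matching in $\{0,\one\}$.

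If a loop is a pair of $B_v$, delete it. Both $|E|$ and $f(B)$ drop by one, and $f(L)$ does not drop. A resolution of $\Sigma'$ extends to $\Sigma$, with the same value of $f$, by inserting the loop into any passage through $v$.

If a digon $\{e,e'\}$ is parallel to a third edge $e''$, delete it at both ends. Then $|E|$ drops by two and $f(B)$ by one. Also $f(L)$ drops by at most one, since the words that agree on $e$ and $e'$ restrict injectively. In a resolution of $\Sigma'$, let $e$ take the place of $e''$, and match $e'$ with $e''$ at both ends. In the oriented case, $e$ is chosen to have the direction of $e''$. This gives a resolution of $\Sigma$ with one more closed trail. In both cases the two inequalities follow.

\paragraph{Adding a loop to the code.}
Let $p$ be the two half-edges of a loop at $v$, with $p\notin B_v\cup L_v$. All even vectors lie in $B_v+L_v$, so $p=b+l$ with $b\in B_v$ and $l\in L_v$. As $l\notin B_v$, there is $b'\in B_v$ with $b'\cdot l=1$. Put
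\[
\theta(y)=(y\cdot b')b+(y\cdot b)b'+(b\cdot l)(y\cdot b')b'.
\]
The map $y\mapsto y+\theta(y)$ is an isometry that fixes $B_v$ pointwise and sends $l$ to $p$. Replace $L_v$ by its image. In the oriented case $b\cdot l=Q_v(p)=0$, so $y\cdot\theta(y)=0$ and the isometry preserves $Q_v$.

A word $y$ induced at $v$ by $\C(L)$ satisfies $y\cdot b=y\cdot p=0$. Hence the single condition $y\cdot b'=0$ ensures $\theta(y)=0$, and at most one dimension of $\C(L)$ is lost. The loop itself is a new word. Thus $f(L)$ does not drop, while $\Gamma$ and $B$ are unchanged.

\begin{proof}[Proof of Proposition~\ref{p:reduce}]
A vertex of degree two can be suppressed without changing $\gamma$ or the defect. If $\Gamma$ is a single loop, both are zero and we take $\Sigma'$ empty. So assume that all degrees are at least four.

If (R3) fails, split a vertex. This applies whenever $L_v$ has a word $S$ of weight two, because then $\lambda_{L_v}(S)=0$ and $\lambda_{B_v}(S)=2$. Every self-dual code of length four or six has such a word, so we may assume that all degrees are at least eight. A loop is either deleted, or added to the code if necessary and then split off. If (R2) fails, delete a digon. In every case $\sum_v3^{|X_v|}$ decreases.
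\end{proof}

\section{The Size of a Reduced System}\label{s:size}

We prove Proposition~\ref{p:size}. Fix a reduced system with $k$ vertices, and write $\gamma=\gamma(\Sigma)$. In this section a \emph{pair} always means a pair of $B$.

\paragraph{Orderings.}
Given a linear ordering of $V$, let $P_v$ and $F_v$ be the sets of half-edges at $v$ leading to earlier and to later vertices. Call $v$ \emph{extreme} if one of them is empty, and \emph{inner} otherwise. A pair inside $F_v$ is a \emph{valley}, and a pair inside $P_v$ is a \emph{peak}. A $B$-cycle $W$ has $\nu(W)\ge1$ valleys and equally many peaks. Put
\[
\gain=\sum_W(\nu(W)-1)+\sum_{v\text{ inner}}e_v(F_v).
\]
All terms are nonnegative.

\begin{lemma}\label{l:order}
An ordering with $x$ extreme vertices has $\gain\le\gamma-2+x$.
\end{lemma}

\begin{proof}
Filtering $\C(L)$ by the first vertex at which a word is nonzero gives
\begin{equation}\label{e:filter}
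f(L)\le\sum_v\dim(L_v)_{F_v}\le|E|/2.
\end{equation}
Counting valleys gives $f(B)=\sum_v\dim(B_v)_{F_v}-\sum_W(\nu(W)-1)$. Since $|E|=\sum_v|F_v|$,
\begin{equation}\label{e:order}
\gamma\ge2+\sum_W(\nu(W)-1)+\sum_ve_v(F_v).
\end{equation}
Each extreme vertex contributes $-1$.
\end{proof}

A \emph{turn} with \emph{tip} $u$ and \emph{hub} $w$ is a pair at $u$ whose two edges both lead to $w$ but do not form a digon. It is \emph{forward} if $u$ comes after $w$, and \emph{backward} otherwise. By (R2), if a bundle contains at least two pairs at $u$, then all of them are turns.

\begin{lemma}\label{l:turns}
Every ordering has at most $2\gain$ forward turns and at most $2\gain$ backward turns.
\end{lemma}

\begin{proof}
By symmetry we consider forward turns. The edges of such a turn lie in two different pairs at its hub $w$. Call the turn \emph{bent} if one of these is a valley.

If a $B$-cycle $W$ contains a bent turn, then $\nu(W)\ge2$. Otherwise $W$ would consist of two increasing paths starting at $w$, and it would pass through $w$ only once. Forward turns are peaks, so $W$ contains at most $\nu(W)\le2(\nu(W)-1)$ bent turns.

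If $w$ is the hub of $j\ge1$ forward turns that are not bent, then at least $2j$ pairs cross $F_w$. Hence $e_w(F_w)\ge j-1$. Neither $F_w$ nor $P_w$ is small, so also $e_w(F_w)\ge1$ by (R3). Thus $j\le2e_w(F_w)$, and the lemma follows by summation.
\end{proof}

\begin{lemma}\label{l:slide}
Order $V\setminus\{v\}$ arbitrarily, and insert $v$ at the first position where $P_v$ is not small. Then either $v$ is inner with $e_v(F_v)\ge1$, or the bundle from $v$ to its immediate predecessor contains a turn with tip $v$.
\end{lemma}

\begin{proof}
If $F_v$ is not small, apply (R3). Otherwise this bundle is the complement in $X_v$ of two small sets. By (R1) it contains at least two pairs.
\end{proof}

We call this insertion \emph{sliding} $v$.

\paragraph{An ordering with few extreme vertices.}
We use $st$-orderings~\cite{LEC}: for any distinct vertices $s,t$ of a block, the block has an ordering from $s$ to $t$ in which all other vertices are inner. A block may be a single bundle.

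\begin{lemma}\label{l:blocks}
Some ordering has at most $5\gamma$ extreme vertices.
\end{lemma}

\begin{proof}
Fix a vertex $r_0$, and let the \emph{root} of a block be its vertex closest to $r_0$. A \emph{leaf} is a block in which only the root may belong to other blocks. Let $n$ be the number of leaves. Choose an $st$-ordering of each block that starts at its root and, unless the block is a leaf, ends at a cut vertex. These orderings have a common extension to $V$, with $n+1$ extreme vertices. We bound $n$.

Let $H$ be a leaf with root $r$. Let $\C_H(B)$ and $\C_H(L)$ consist of the vectors on $E(H)$ that satisfy the conditions of $B$ and of $L$, respectively, at all vertices other than $r$. Both lie in $Z(H)$. Let $\gamma_H$ be the codimension of their sum. Since $\C(B)\cap\C(L)=\{0,\one\}$, the number $\gamma$ is the codimension of $\C(B)+\C(L)$ in $Z(\Gamma)$. Projecting $Z(\Gamma)$ onto the direct sum of the spaces $Z(H)$ shows that $\sum_H\gamma_H\le\gamma$.

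\emph{We claim that if $\gamma_H=0$, then $H$ contains three turns with hub $r$.}

Pair the half-edges of $H$ at $r$ by following the $B$-cycles through $H$. The restriction of $\C_H(L)$ to $r$ is self-orthogonal, because $\sum_vx_v\cdot y_v=0$ for all vectors $x,y$ on $E(H)$. Extend it to a self-dual code. These choices impose no new conditions on $\C_H(B)$ and $\C_H(L)$, which meet in $\{0,\one\}$ since $H-r$ is connected. So the formula defining $\gamma$ gives $\gamma_H$ on $H$. The proofs of Lemmas~\ref{l:order} and~\ref{l:turns} use nothing about the codes at an extreme vertex except self-duality. Therefore every $st$-ordering of $H$ starting at $r$ has gain zero, and no turn has both its tip and its hub in $H-r$.

Take such an ordering. By (R3), at each vertex $v\ne r$ one of $P_v,F_v$ is small. If $F_v$ is small at the second vertex $v$, then the bundle $vr$ contains three pairs at $v$, as claimed. Otherwise, let $u\ne r$ be the last vertex with $P_u$ small. For each later vertex $w$ the set $P_w$ contains three pairs, so $u$ is not the only earlier neighbour of $w$. Slide $u$. It moves to a later position and, by Lemma~\ref{l:slide}, becomes inner with positive excess. All other inner vertices stay inner. This $st$-ordering has positive gain, a contradiction. The claim follows.

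The turns given by the claim are forward in our ordering of $V$. Lemmas~\ref{l:order} and~\ref{l:turns} yield $3(n-\gamma)\le2(\gamma+n-1)$, so $n\le5\gamma-2$.
\end{proof}

\paragraph{Counting vertices.}
We now rearrange this ordering so that a constant fraction of the vertices have positive excess.

\begin{lemma}\label{l:vertices}
We have $k\le118000\,\gamma$.
\end{lemma}

\begin{proof}
The ordering of Lemma~\ref{l:blocks} has gain at most $6\gamma$, so there are at most $24\gamma$ turns. Let $Y$ consist of the extreme vertices, the vertices with $e_v(F_v)\ge1$, and the tips of turns. Then $|Y|\le35\gamma$. By (R3), the other vertices split into the set $U$ of those with $P_v$ small and the set $D$ of those with $F_v$ small. At a vertex outside $Y$, no bundle contains two pairs. Put $p=1/240$.

\emph{Step 1: almost every vertex of $U$ is the only earlier neighbour of some vertex.}
Let $U_0\subseteq U$ be the set of exceptions. Select each vertex of $U_0$ independently with probability $p$, and let $A$ consist of the selected vertices with no selected earlier neighbour. Then $A$ is independent. A vertex of $U$ has at most two earlier neighbours, so $\mathbb E|A|\ge p|U_0|-2p^2k$.

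Slide all vertices of $A$. They move to later positions, and the gain becomes at least $|A|$. A vertex can become extreme only if all its earlier neighbours were selected, and then it has at least two of them. The expected number of such vertices is at most $p^2k$. Lemma~\ref{l:order} gives $p|U_0|-3p^2k\le6\gamma$. Hence
\[
|U_0|+|Y|\le n_0:=3pk+6\gamma/p+35\gamma.
\]

\emph{Step 2: $U$ and $D$ are covered by few paths.}
Return to the original ordering. For $v\in U\setminus U_0$, choose a vertex $v^+$ whose only earlier neighbour is $v$. The map $v\mapsto v^+$ is injective. Moreover $v^+\notin D$, since otherwise the bundle $vv^+$ would contain three pairs at $v^+$. Thus the links $vv^+$ with $v^+\in U$ partition $U$ into at most $n_0$ increasing paths. Symmetrically, $D$ is partitioned into at most $n_0$ monotone paths. We may assume that $|U|\ge|D|$.

Call $v\in U$ \emph{regular} if it is not an end of its path and has no neighbours in $U$ except its two path neighbours. Any other adjacency within $U$ has its later end at the start of a path, so there are at most $2n_0$ such adjacencies. Hence at most $4n_0$ vertices of $U$ are not regular.

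Let $v$ be regular. The bundle to its path predecessor is $P_v$, which is small. The bundle $vv^+$ is small at $v^+\notin Y$, so it is a single edge or a digon, and it is small at $v$ too. The remaining half-edges at $v$ contain two pairs. Therefore $v$ has two distinct neighbours outside $U$.

\emph{Step 3: reinserting $U$.}
Choose an independent set $A'$ containing at least half of the regular vertices. Keep the ordering of $D\cup Y$, and insert the non-regular vertices of $U$ anywhere. Insert each regular vertex not in $A'$ between two of its neighbours outside $U$. Finally, slide the vertices of $A'$.

Only vertices of $Y$, ends of the paths in $D$, and non-regular vertices of $U$ can be extreme. There are at most $7n_0$ of these. By Lemma~\ref{l:order},
\[
\frac{k-35\gamma}{4}-2n_0\le|A'|\le\gain\le\gamma+7n_0.
\]
So $k\le40n_0=k/2+59000\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:size}]
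By~\eqref{e:filter}, $\sum_W(|W|/2-1)=|E|/2-f(B)\le\gamma+k$, where $W$ ranges over the $B$-cycles. A cycle of length at least three contributes at least $|W|/6$. So at most $6(\gamma+k)$ edges lie outside digons.

Let $d_v$ be the number of digons at $v$. Represent $L_v$ by~\eqref{e:local}, and let $T$ be the submatrix of $T_v$ indexed by these digons. Choose a nonsingular submatrix $T[A,A']$ with $A\cap A'=\emptyset$ of maximum order $\rho$. By maximality, its Schur complement is diagonal on the remaining $d_v-2\rho$ indices. On these indices $T$ is thus a diagonal matrix plus a matrix of rank at most $\rho$, and $I+J=T+T^\top$ has rank at most $2\rho$. Hence $d_v-2\rho-1\le2\rho$, that is, $\rho\ge(d_v-1)/4$.

Given an ordering, let $P$ and $F$ be the sets of digons from $v$ to earlier and to later vertices. Then
\[
e_v(F_v)\ge\rk T[P,F]-2.
\]
This is trivial for extreme $v$. For inner $v$, consider the vectors $(0,c)$ with $c$ even and supported in $F$. If such a vector lies in $(B_v)_{F_v}\oplus(L_v)_{F_v}$, then $Tc$ is constant on $P$ by~\eqref{e:local}. This gives the stated bound on the codimension.

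Order the vertices by independent uniform times in $[0,1]$. If $v$ has time $t$, each index of $A$ lies in $P$ with probability $t$, and each index of $A'$ lies in $F$ with probability $1-t$. These events are independent by (R2). The retained rows of $T[A,A']$ are linearly independent. Fixing a column basis for them shows that the expected rank of $T[P,F]$ is at least $t(1-t)\rho$. Integrating over $t$ and using~\eqref{e:order}, we get
\[
\gamma\ge\sum_v\Bigl(\frac{d_v-1}{24}-2\Bigr).
\]
So the number $\sum_vd_v$ of edges in digons is at most $24\gamma+49k$. Altogether $|E|\le30\gamma+55k$, and Lemma~\ref{l:vertices} completes the proof.
\end{proof}

\section{A Code on the Affine Plane}\label{s:code}

It remains to prove Proposition~\ref{p:code}. Codes on incidence graphs of planes with Reed--Solomon components were studied by H{\o}holdt and Justesen~\cite{HJ}. We need binary self-orthogonal components. We obtain them from a digit-by-digit basis, modelled on Steinberg's tensor product theorem, and a monotone rule that is sensitive to noise in the spirit of~\cite{BKS}.

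\paragraph{A basis.}
Consider the following eight polynomials in $x,y,a$, where $b=y+ax$:
\[
\Phi=\{1,\ x,\ y,\ xy,\ a,\ b,\ ab,\ axy\}.
\]

\begin{lemma}\label{l:basis}
The $q^3$ products $\prod_{i=0}^{m-1}\varphi_i^{2^i}$ with $\varphi_i\in\Phi$ form a basis of the $\F_q$-valued functions on the flags.
\end{lemma}

\begin{proof}
Give $x$ and $a$ degree one and $y$ degree two, so that all members of $\Phi$ are homogeneous. Since $ax=b+y$ and $ay=ab+a^2x$, the set $\Phi$ generates $\F_q[x,y,a]$ as a graded module over $\F_q[x^2,y^2,a^2]$. By iteration, the products generate it as a graded module over $\F_q[x^q,y^q,a^q]$. Replacing $x^q,y^q,a^q$ by $x,y,a$ in a nonconstant coefficient preserves the function and lowers the degree. By induction on the degree, the products span all functions. Their number equals the dimension.
\end{proof}

To each product associate two subsets of $\Z_m$:
\[
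A=\{i:\varphi_i\in\{x,y,xy,axy\}\},\qquad A'=\{i:\varphi_i\in\{a,b,ab,axy\}\}.
\]
At a line, $\varphi_i$ has degree at most two in any affine parameter, and it is constant unless $i\in A$. The same holds at a point with $A'$ in place of $A$.

\paragraph{The exponents.}
Let $m=h\ell$ with integers $h\ge3$ and $\ell\ge1$, and let $\theta>0$. For $j\in\Z_m$ and $A\subseteq\Z_m$, put $I_j=\{j,\dots,j+\ell-1\}$ and
\[
S_j(A)=2|A\cap I_j|-\ell,\qquad
\Psi(A)=\frac1\ell\sum_{j\in\Z_m}\sinh\frac{\theta\,(S_j(A)+5)}{\sqrt\ell}.
\]
Call $A$ \emph{light} if $\Psi(A)<0$. This property is invariant under cyclic shifts. Let $N$ be the set of positive integers $\sum_{i\in A}\eta_i2^i$ with $A\subseteq\{0,\dots,m-1\}$ light and $\eta_i\in\{0,1,2\}$.

\begin{lemma}\label{l:carry}
No sum $n+n'$ with $n,n'\in N$ is divisible by $q-1$.
\end{lemma}

\begin{proof}
Suppose that $q-1$ divides $n+n'$, where $n,n'$ come from light sets $A_1,A_2$. Represent each nonzero term $\eta_i2^i$ by a token at $i$ or $i+1$ in $\Z_m$. Position $i$ receives $n_i\le4$ tokens. While possible, replace two tokens at some position $i$ by one at $i+1$. This preserves the total value modulo $2^m-1$ and never removes the last token. So it ends with exactly one token at each position.

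If $\kappa_i$ replacements occur at $i$, then $n_i+\kappa_{i-1}=1+2\kappa_i$. Considering the largest $\kappa_i$ shows that all $\kappa_i\le3$. Summing over $I_j$ gives $\sum_{i\in I_j}n_i\ge\ell-3$. At most two of these tokens come from an index outside $I_j$, so $|A_1\cap I_j|+|A_2\cap I_j|\ge\ell-5$. Thus $(S_j(A_1)+5)+(S_j(A_2)+5)\ge0$ for every $j$. As $\sinh$ is odd and increasing, $\Psi(A_1)+\Psi(A_2)\ge0$, a contradiction.
\end{proof}

\begin{lemma}\label{l:noise}
For every $\varepsilon>0$ there are $\theta$ and $h$ such that, for all large $\ell$, at least $(1/4-\varepsilon)q^3$ products have both $A$ and $A'$ light.
\end{lemma}

\begin{proof}
Choose a product uniformly at random, and encode the events $i\in A$ and $i\in A'$ by signs. Both signs are unbiased, their correlation is $-1/2$, and different indices are independent. Let $\ell\to\infty$. By Donsker's theorem~\cite{Billingsley}, the partial sums divided by $\sqrt\ell$ converge to two standard Brownian motions on $[0,h]$ with correlation $-1/2$. Let $W_t,W'_t$ be their increments over the cyclic interval $[t,t+1]$ modulo $h$. Then $(\Psi(A),\Psi(A'))$ converges in distribution to
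\[
(Y_h,Y'_h)=\int_0^h\bigl(\sinh\theta W_t,\ \sinh\theta W'_t\bigr)\,dt.
\]

Split this integral into unit intervals. Apart from the last one, the terms form a centred stationary $1$-dependent sequence with all moments finite. By the central limit theorem for such sequences~\cite{HR}, $(Y_h,Y'_h)/\sqrt h$ converges to a centred Gaussian vector as $h\to\infty$.

Jointly Gaussian standard variables $W,W'$ with correlation $r$ satisfy
\[
\mathbb E[\sinh\theta W\,\sinh\theta W']=e^{\theta^2}\sinh(\theta^2r).
\]
Away from the last interval, $W_s$ has correlation $\max(0,1-|s-t|)$ with $W_t$, and $-1/2$ times this with $W'_t$. So the limit has positive variances and correlation
\[
-\frac{\int_0^1\sinh(\theta^2r/2)\,dr}{\int_0^1\sinh(\theta^2r)\,dr}.
\]
This tends to zero as $\theta\to\infty$, so the probability of the open negative quadrant tends to $1/4$. Choose first $\theta$, then $h$, and then $\ell$ sufficiently large.
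\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:code}]
Choose the parameters by Lemma~\ref{l:noise}. Property (ii) is Lemma~\ref{l:carry}. Let $\widehat K$ be the space of all $\F_q$-valued functions on the flags that satisfy (iii). It contains every product with $A$ and $A'$ light, so its dimension is at least $(1/4-\varepsilon)q^3$ by Lemma~\ref{l:basis}.

Cyclic shifts of light sets are light, and $t^q=t$ on $\F_q$. Hence $\widehat K$ is closed under pointwise squaring, and so under the pointwise trace $\mathrm{Tr}\colon\F_q\to\Z_2$. If $(\alpha_i)$ and $(\beta_i)$ are trace-dual bases of $\F_q$, then every $w\in\widehat K$ equals $\sum_i\beta_i\mathrm{Tr}(\alpha_iw)$. Thus the binary functions in $\widehat K$ span it, and they form the required code $K$.
\end{proof}

\end{document}
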